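\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Uniformly small symplectomorphisms of the four-torus\\
and of products of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A basic question about symplectic isotopies is whether their
existence survives uniform limits. For a closed symplectic manifold
$M$, let $\Symp(M)$ be the group of symplectomorphisms, and let
$\Symp_0(M)$ consist of those joined to the identity by a smooth
path in $\Symp(M)$. It is an open problem whether $\Symp_0(M)$ is
always closed in $\Symp(M)$ for the $C^0$ topology, see
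\cite[Chapter 14]{ms}, \cite{jan} and \cite{amw}.

We solve this problem for the standard $4$-torus, for products of
two surfaces, and for some related $4$-manifolds. The torus is the
main example. Its symplectic mapping class group is unknown, and
our argument does not require a computation of it.

Let $(\Sigma,\tau)$ and $(F,\sigma)$ be closed connected surfaces
with area forms, where $F$ has positive genus. A homomorphism
$\pi_1(\Sigma)\to\Symp(F)$ defines a flat bundle
$M=(\tilde\Sigma\times F)/\pi_1(\Sigma)$ with symplectic form
$\omega=\tau+\sigma$. We call $M$ {\it split} if $\Sigma$ can be
cut into planar pieces along disjoint simple closed curves
$c_1,\dots,c_m$ with trivial holonomy. We take these curves to be
essential, unless $\Sigma$ is a sphere, when we take a single curve.

Every product of two surfaces is split, apart from
$S^2\times S^2$, where the problem is settled by Gromov's work
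\cite{gr}. The product of a circle with the mapping torus of an
area-preserving map of $F$ is split, and this includes the
Kodaira--Thurston manifold. A linear form on $\R^4/\Z^4$ is split
whenever some rational $3$-torus has closed characteristics, since
we may take $F$ to be a complementary $2$-torus inside it. This
covers all rational linear forms.

\begin{theorem}\label{main}
Let $M$ be split. There exists $\epsilon>0$ such that every
symplectomorphism at $C^0$ distance less than $\epsilon$ from the
identity lies in $\Symp_0(M)$. Hence $\Symp_0(M)$ is open and closed
in $\Symp(M)$ for the $C^0$ topology.

Moreover, any smooth family of symplectomorphisms within $\epsilon$
of the identity, parameterized by a compact manifold, is
null-homotopic in $\Symp(M)$.
\end{theorem}

On the torus it is enough to control one coordinate along one
hypersurface, and this gives information about all
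symplectomorphisms. Give $\R^4$ the form
$dx_1\wedge dy_1+dx_2\wedge dy_2$, and let $T_n$ be its quotient by
the lattice $n\Z\times\Z^3$, where the period $n$ is that of $x_1$.
Thus $T_1=T^4$.

\begin{theorem}\label{torus}
Let $\phi\in\Symp(T^4)$ act trivially on homology and let $\Phi$ be
a lift to $\R^4$. If the oscillation of $x_1\circ\Phi$ on the
hyperplane $\{x_1=0\}$ is less than $n$, then the symplectomorphism
of $T_n$ induced by $\Phi$ lies in $\Symp_0(T_n)$. In particular,
this conclusion holds for all sufficiently large $n$.

Similarly, for $k\ge1$, every class in the kernel of the evaluation
map $\pi_k\Symp_0(T^4)\to\pi_k(T^4)$ lifts to zero in
$\pi_k\Symp_0(T_n)$ for all sufficiently large $n$.
\end{theorem}

So any difference between the homotopy type of the group of
homologically trivial symplectomorphisms of $T^4$ and that of its
subgroup of translations disappears, one class at a time, in finite
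covers. Recall that a symplectic homeomorphism is a homeomorphism
which is a uniform limit of symplectomorphisms.

\begin{corollary}\label{cor}
(i) If $M$ is split, two symplectomorphisms of $M$ which are joined
by a continuous path of symplectic homeomorphisms are joined by a
smooth path of symplectomorphisms.

(ii) The group $\Ham(T^4)$ is $C^0$-closed in $\Symp(T^4)$.
\end{corollary}

The closest earlier result is due to M. Atallah, C. Y. Mak and
W. Wu \cite{amw}. They prove $C^0$-closedness for positive rational
surfaces, with a few exceptions, using holomorphic foliations,
inflation, and the knowledge of symplectic mapping class groups
available there, for which see \cite{llw}. A. Jannaud \cite{jan}
used barcodes to separate powers of Dehn twists from the identity
component in certain Liouville domains. For ruled surfaces
D. McDuff \cite{mcd01} computed the components of the
symplectomorphism group in a range of cohomology classes. The $C^0$
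flux conjecture, see \cite{lmp}, is a different statement, as it
concerns the closure of $\Ham$ inside $\Symp_0$. As far as we know,
the problem above had not been settled for any closed $4$-manifold
which is neither rational nor ruled.

Our method comes from R. Hind's work on Lagrangian spheres
\cite{hind}, which builds on \cite{gr}. There an almost-complex
structure adapted to the object under study is joined to a standard
one, and the foliations by holomorphic spheres produce a smooth
isotopy. The spheres meet a fixed holomorphic curve once, so the
corrections needed along that curve become a problem about
diffeomorphisms of a surface. Linear interpolation of forms and
Moser's theorem then make the isotopy symplectic. A torus contains
no holomorphic spheres. We obtain them by cutting $M$ along the
hypersurfaces $c_i\times F$ and along their images, and capping off
the pieces. The fibers $\{z\}\times F$ then play the part of the
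diagonal in \cite{hind}.

Section $2$ gives a criterion for a smooth isotopy to be replaced by
a symplectic one. Section $3$ uses holomorphic spheres to construct
such isotopies on the product of $F$ with a planar surface. The
cutting argument and the proofs of the results above are in
section $4$.

The problem remains open for general $4$-manifolds, including $T^4$
with a generic irrational linear form. We do not show that our
isotopies are $C^0$-small, and we do not know whether the passage to
a cover in Theorem \ref{torus} is necessary.

Throughout, the given data may depend smoothly on a parameter in a
compact manifold, and the conclusions then hold smoothly in this
parameter. We omit it from the notation. Every choice which has to
vary with the parameter is made from a convex or weakly contractible
set.

\section{Forms which are positive on the leaves}

In this section $M$ is any flat bundle as above. We regard $\sigma$,
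and also $2$-forms on $\Sigma$, as closed forms on $M$, and we orient
$M$ by $\tau\wedge\sigma$. The {\it leaves} are the images of the
surfaces $\tilde\Sigma\times\{y\}$. A $2$-form $\mu$ is positive on
the leaves exactly when $\mu\wedge\sigma>0$, and is positive on a
fiber exactly when $\mu\wedge\tau>0$ along that fiber.

We call a diffeomorphism $f$ of $M$ {\it admissible} if $f^*\omega$
is positive on all leaves and on at least one fiber.

\begin{theorem}\label{moser}
Suppose that $\phi\in\Symp(M)$ is joined to the identity by a smooth
path of admissible diffeomorphisms. Then $\phi\in\Symp_0(M)$.
\end{theorem}

The proof combines W. Thurston's construction of symplectic forms on
fibrations \cite{th} with inflation in the sense of F. Lalonde and
D. McDuff \cite{lm}.

\vspace{0.1in}
{\bf Proof of theorem}

Let $f_s$, $0\le s\le1$, be the path. Then $\omega_s=f_s^*\omega$ is
a loop of cohomologous symplectic forms based at $\omega$. We will
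contract this loop.

First we choose a smooth family of $2$-forms $\beta_s$ on $\Sigma$
such that
$$\beta_s\ge0,\qquad \int_\Sigma\beta_s=\int_\Sigma\tau,\qquad
\omega_s\wedge\beta_s\ge0,\qquad \beta_0=\beta_1=\tau.$$
Near a given $s$, we may use a fixed form supported in a small disk
over which $\omega_s$ is positive on the fibers. Near $s=0$ and
$s=1$ we may use $\tau$. The conditions are convex, so a partition of
unity in $s$ gives the family.

The form $\sigma+\beta_s$ is cohomologous to $\omega$. For any
$2$-form $\mu$ we have
\begin{equation}\label{square}
\big((1-t)\mu+t(\sigma+\beta_s)\big)^2
=(1-t)^2\mu^2+2t(1-t)\,\mu\wedge(\sigma+\beta_s)
+2t^2\sigma\wedge\beta_s .
\end{equation}
If $\mu=\omega_s$, this is positive for all $0\le t<1$. Now let
$\mu=(1-r)\omega_s+r\omega$ with $0\le r\le1$. Then
$\mu\wedge\beta_s\ge0$, and $\mu\wedge\sigma$ has a positive lower
bound independent of $r$ and $s$, while $\mu^2$ is bounded. Hence
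there is a $T<1$ such that (\ref{square}) is positive at $t=T$ for
all $r$ and $s$.

We deform the loop in three stages. First, with $\mu=\omega_s$, we
increase $t$ from $0$ to $T$. Next, keeping $t=T$, we increase $r$
from $0$ to $1$. This brings us to the loop
$$\sigma+(1-T)\tau+T\beta_s.$$
Finally we move the area form $(1-T)\tau+T\beta_s$ linearly to
$\tau$. All of these forms are symplectic and cohomologous to
$\omega$, and at $s=0$ and $s=1$ they equal $\omega$.

Apply Moser's theorem along this deformation, using primitives given
by Hodge theory. We obtain diffeomorphisms $g_s$, depending smoothly
on $s$, with $g_s^*\omega=\omega_s$ and $g_0=g_1=\id$. Then
$f_s\circ g_s^{-1}$ is a path of symplectomorphisms from the identity
to $\phi$. This proves the theorem.

\section{Products with a planar surface}

We will use three known results. Write $\tilde F$ for the universal
cover of $F$.

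\begin{enumerate}
\item[(A)] The group $\G$ of diffeomorphisms of $\tilde F$ which
commute with all deck transformations is contractible. Indeed, it is
the universal cover of the identity component of the diffeomorphism
group of $F$, which is homotopy equivalent to $T^2$ in genus one and
is contractible in higher genus \cite{ee}.

\item[(B)] Let $P$ be a compact connected planar surface with
nonempty boundary. The diffeomorphisms of $P$ which equal the
identity near $\p P$, and are homotopic to the identity relative to
$\p P$, form a weakly contractible group \cite{ep}, \cite{sm},
\cite{es}.

\item[(C)] Let $S$ be an embedded symplectic sphere in a closed
connected symplectic $4$-manifold $X$. If $S\cdot S>0$ then $X$ is
simply connected. If $S\cdot S=0$ then $X$ is diffeomorphic to an
$S^2$-bundle over a closed orientable surface, blown up at $k\ge0$
points, and $[S]$ is the class of a fiber. If in addition $k=0$ and
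the base has positive genus, then for every tame almost-complex
structure $J$ the $J$-holomorphic spheres in the class $[S]$ are
embedded and form the fibers of a smooth fibration of $X$. This
fibration depends smoothly on $J$. These results are due to McDuff
\cite{mcd90}, see also \cite{we}.
\end{enumerate}

Let $P$ be as in (B), with an area form $\tau$. Give $P\times F$ the
form $\omega=\tau+\sigma$ and let $q$ be the projection to $F$. A
diffeomorphism $f$ of $P\times F$ which equals the identity near the
boundary will be called {\it positive} if $f^*\omega$ is positive on
every surface $P\times\{y\}$. It will be called {\it null} if it has
a lift to the universal cover which equals the identity near the
whole boundary. Such a lift commutes with deck transformations.

\begin{theorem}\label{piece}
A positive null diffeomorphism of $P\times F$ is isotopic to the
identity through positive diffeomorphisms.
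\end{theorem}

Holomorphic spheres will give us fibrations over $F$, but these need
not agree with $q$ near the boundary. We correct them with the next
lemma. Fix a complex structure on $F$ inducing its orientation. Let
$D$ be a closed disk with an area form and a complex structure
inducing the same orientation, and identify it smoothly with
$\{|z|\le4\}$. A smooth family $k_z\in\G$, $z\in D$, defines a map
$(z,y)\mapsto k_z(y)$, which descends to a submersion
$D\times F\to F$. Its fibers are the graphs of the maps
$z\mapsto k_z^{-1}(y)$.

\begin{lemma}\label{flat}
Suppose that these graphs are holomorphic, and let $\gamma$ be a
smooth path in $\G$ from the identity to $k_0$. Then there is a
family $k'_z\in\G$ whose graphs are symplectic, with $k'_z=k_z$ near
$\p D$ and $k'_z=\id$ for $|z|\le1$. It depends smoothly on $k$ and
$\gamma$, and it is identically equal to $\id$ if they are.
\end{lemma}

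We first deduce the theorem.

\vspace{0.1in}
{\bf Proof of theorem}

Let $f$ be the diffeomorphism. The map $p=q\circ f^{-1}$ is a
fibration with symplectic fibers, equal to $q$ near the boundary.

Attach a disk to each boundary circle of $P$ to form a sphere
$\hat P$, and extend $\tau$ to an area form. Extend $f$ by the
identity and $p$ by $q$ to $X=\hat P\times F$. Let $D_1,\dots,D_l$ be
disjoint disks, slightly larger than the attached ones, over which
$f=\id$. Choose coordinates on $D_i$ so that the attached disk lies
in $\{|z|<1\}$.

Let $J_0$ be a product complex structure on $X$. Choose a compatible
almost-complex structure $J_1$ which preserves the tangent planes to
the fibers of $p$ and their symplectic orthogonals, and which equals
$J_0$ on each $D_i\times F$. Join the two by a path $J_s$ of tame
structures, all equal to $J_0$ on each $D_i\times F$.

By (C), the $J_s$-holomorphic spheres in the class of
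$\hat P\times\{y\}$ are the fibers of a fibration of $X$. For
$z\in D_i$ the surface $\{z\}\times F$ is $J_s$-holomorphic. By
positivity of intersections, it meets each sphere exactly once and
transversally. Over each $D_i$ the spheres are therefore holomorphic
graphs.

Define $\pi_s:X\to F$ by sending each sphere to its intersection with
$\{0\}\times F\subset D_1\times F$. Then $\pi_0=q$ and $\pi_1=p$. The
map $\pi_s$ has a unique equivariant lift
$\hat P\times\tilde F\to\tilde F$ which is the identity on this copy
of $\tilde F$. Restricting the lift to $\{z\}\times\tilde F$ gives
elements
$$k^i_{s,z}\in\G,\qquad z\in D_i .$$
They equal the identity for $s=0$. They also equal the identity for
$s=1$, because $f$ is null and so has a lift to
$\hat P\times\tilde F$ which is the identity over all of the $D_i$.

By (A) we can contract each loop $s\mapsto k^i_{s,0}$. This gives
paths $\gamma^i_s$ from the identity to $k^i_{s,0}$ which are
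constant for $s=0$ and $s=1$. Apply Lemma \ref{flat} over each $D_i$
and restrict to $P\times F$. We obtain a path of fibrations
$p_s:P\times F\to F$ with symplectic fibers, all equal to $q$ near
the boundary, with $p_0=q$ and $p_1=p$.

Choose vector fields $Z_s$, vanishing near the boundary, with
$dp_s(Z_s)=-\p p_s/\p s$. Integrating them gives an isotopy $f_s$
with $f_1=f$ and $p_s\circ f_s=q$. Each $f_s$ is positive, because
the fibers of $p_s$ are symplectic and the sign can be checked near
the boundary. Each $f_s$ is also null.

Finally, $q\circ f_0=q$, so $f_0(z,y)=(g_y(z),y)$ for a family of
diffeomorphisms $g_y$ of $P$. Since $f_0$ is null, $g_y$ has a lift
to the universal cover of $P$ which fixes the whole boundary. Hence
$g_y$ is homotopic to the identity relative to $\p P$. By (B) we can
contract the family $g_y$, $y\in F$. The resulting isotopy of $f_0$
to the identity preserves each $P\times\{y\}$ with its orientation,
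and so consists of positive diffeomorphisms. This proves the theorem.

\vspace{0.1in}
{\bf Proof of lemma}

Fix a smooth nondecreasing function $\rho$ on $[0,4]$ which vanishes
on $[0,3]$ and satisfies $\rho(r)=r$ near $4$. The map
$\chi(z)=\rho(|z|)z/|z|$ of $D$ is smooth and has nonnegative
Jacobian. Reparameterize $\gamma$ so that $\gamma_r=\id$ for $r\le1$
and $\gamma_r=k_0$ for $r\ge2$, and set
$$k'_z=\left\{\begin{array}{ll}
\gamma_{|z|} & \mbox{if } |z|\le3,\\
k_{\chi(z)} & \mbox{if } |z|\ge2.
\end{array}\right.$$
Fix $y$, and write $u(z)=k_z^{-1}(y)$ and $v(z)=(k'_z)^{-1}(y)$. For
$|z|\le3$ the map $v$ depends only on $|z|$, so $v^*\sigma=0$. For
$|z|\ge2$ we have $v=u\circ\chi$, so
$v^*\sigma=\chi^*u^*\sigma\ge0$, as $u$ is holomorphic. Thus
$\tau+v^*\sigma>0$ everywhere, and the graph of $v$ is symplectic.
The other assertions are clear from the formula.

\section{Cutting along hypersurfaces}

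From now on $M$ is split. Choose disjoint closed annular
neighborhoods $A_i$ of the curves $c_i$. The holonomy is trivial over
each $A_i$. It is also trivial over each planar piece $P$ obtained by
cutting $\Sigma$ along the $c_i$, since $\pi_1(P)$ is normally
generated by the boundary curves. We may therefore write the
corresponding parts of $M$ as $A_i\times F$ and $P\times F$. Set
$Y_i=c_i\times F$.

\begin{theorem}\label{wall}
Suppose that $\phi\in\Symp(M)$ is joined to the identity by a
homotopy during which each $Y_i$ stays in the interior of
$A_i\times F$. Then $\phi\in\Symp_0(M)$.
\end{theorem}

With parameters, the conclusion says that the given family is
null-homotopic in $\Symp(M)$. The results of the introduction follow
quickly.

\vspace{0.1in}
{\bf Proof of Theorem \ref{main}}

Take $\epsilon$ smaller than the injectivity radius of $M$ and the
distance from each $Y_i$ to $\p A_i\times F$. Then the homotopy along
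short geodesics satisfies the hypothesis of Theorem \ref{wall}. Thus
$\Symp_0(M)$ is an open subgroup for the $C^0$ topology, and so is
also closed.

\vspace{0.1in}
{\bf Proof of Theorem \ref{torus}}

Regard $T_n$ as the product of the $(x_1,y_1)$-torus $\Sigma$ and the
$(x_2,y_2)$-torus $F$, with $c_1=\{x_1=0\}$. After composing $\Phi$
with a translation we may assume that $|x_1\circ\Phi|<a<n/2$ on
$\{x_1=0\}$. The linear homotopy from the identity to $\Phi$ descends
to $T_n$, and Theorem \ref{wall} applies with $A_1=\{|x_1|\le a\}$.
The hypothesis holds for large $n$ because $\Phi-\id$ is periodic.

A class in the kernel of the evaluation map is represented by a
smooth family over $S^k$ which lifts to a family $\Phi$ on $\R^4$.
The maps $\Phi-\id$ are uniformly bounded, so for large $n$ Theorem
\ref{wall} applies to the whole family. This use of finite covers to
make a bounded map small is borrowed from the torus trick \cite{ki}.

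\vspace{0.1in}
{\bf Proof of Corollary \ref{cor}}

By Theorem \ref{main}, the closure of $\Symp_0(M)$ in the group of
symplectic homeomorphisms contains the $\epsilon$-neighborhood of the
identity. It is therefore an open subgroup, and contains the path
component of the identity. Its intersection with $\Symp(M)$ is
$\Symp_0(M)$, which gives (i).

For (ii), consider the mean displacement
$$m(\phi)=\int_{[0,1]^4}(\Phi-\id)\in\R^4/\Z^4,\qquad
\phi\in\Symp_0(T^4).$$
Along a symplectic isotopy its derivative is the mean of the
generating vector field $Z$, which $\omega$ identifies with the class
$[\iota_Z\omega]$. So $m$ is the flux homomorphism, and its kernel is
$\Ham(T^4)$, see \cite[Chapter 10]{ms}. As $m$ is $C^0$-continuous,
$\Ham(T^4)$ is closed in $\Symp_0(T^4)$. The latter is closed in
$\Symp(T^4)$ by Theorem \ref{main}.

\vspace{0.1in}

To prove Theorem \ref{wall} we cut off $\phi$ near each $Y_i$. For
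area-preserving maps of surfaces, cutting off near a curve is a
familiar step in fragmentation arguments, see \cite{epp}. Here we ask
only that the cut-off be positive, and make no estimate of its size.

Let $A$ be a closed annulus with an area form $\tau$ and core circle
$c$, and let $N\subset\mathrm{int}\,A$ be a smaller closed annular
neighborhood of $c$. Let
$$\iota:N\times F\to\mathrm{int}\,A\times F$$
be a symplectic embedding, together with a homotopy in $A\times F$
from the inclusion to $\iota$. The homotopy determines a lift
$\tilde\iota$ to universal covers.

\begin{lemma}\label{cut}
There is a positive diffeomorphism $f$ of $A\times F$ with a lift to
the universal cover which equals the identity near the boundary and
equals $\tilde\iota$ near the preimage of $c\times F$.
\end{lemma}

{\bf Proof of Theorem \ref{wall}}

Apply Lemma \ref{cut} in each $A_i\times F$ to the restriction of
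$\phi$ to a thin neighborhood of $Y_i$, and extend by the identity.
This gives a diffeomorphism $f$ of $M$ which equals $\phi$ near the
$Y_i$, and such that $f^*\omega$ is positive on the leaves.

The restriction of $f$ to each $A_i\times F$ is positive and null. By
Theorem \ref{piece}, we can join $f$ to the identity through
diffeomorphisms which are supported in the $A_i\times F$ and positive
there. They are admissible, since they fix the fibers lying outside
the annuli.

Next set $h=\phi^{-1}\circ f$. This is the identity near the $Y_i$,
so it defines a diffeomorphism of each piece $P\times F$. It is
positive there because $h^*\omega=f^*\omega$.

We claim that $h$ is null on each piece. If $\Sigma$ is a sphere then
the pieces $P$ are disks and this is automatic, as
$\p P\times\tilde F$ is connected. Otherwise the $c_i$ are essential,
so the components of the preimages of $A_i\times F$ and $P\times F$
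in the universal cover $\tilde M$ are universal covers of these sets.
Let $\tilde\phi$ be the lift to $\tilde M$ determined by our
homotopy. Let $\tilde f$ be the lift which is given by Lemma
\ref{cut} over the annuli and is the identity elsewhere. These two
lifts agree near the entire preimage of the $Y_i$. Hence
$\tilde\phi^{-1}\circ\tilde f$ is the identity there, and it
restricts to the required lift of $h$ on each piece.

Theorem \ref{piece} now gives an isotopy $h_s$ from $h$ to the
identity, equal to the identity near the $Y_i$ and positive on each
piece. The path $\phi\circ h_s$ joins $f$ to $\phi$. It is admissible
because $(\phi\circ h_s)^*\omega=h_s^*\omega$ is positive on the
leaves and equals $\omega$ near the $Y_i$. Altogether $\phi$ is
joined to the identity by an admissible path, and Theorem \ref{moser}
finishes the proof.

\vspace{0.1in}
{\bf Proof of Lemma \ref{cut}}

The circle $c$ divides $A$ into annuli $A_\pm$ and divides $N$ into
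annuli $N_\pm$. Let $\p_\pm A$ be the boundary circle of $A$ lying in
$A_\pm$. The hypersurface $\iota(c\times F)$ is connected and
homologous to $c\times F$. It therefore divides $A\times F$ into two
compact connected regions $V_\pm$, with $\p_\pm A\times F\subset
V_\pm$. Since $\iota$ preserves orientation,
$\iota(N_\pm\times F)\subset V_\pm$. We construct $f$ as a map
$A_+\times F\to V_+$. The other side is treated in the same way.

Attach a disk to $A_+$ along $\p_+A$, and let $D_1$ be its union with
a collar of $\p_+A$ so thin that $D_1\times F$ misses the image of
$\iota$. Attach a disk to $N_+$ along $c$, and call the result $D_2$.
Extend $\tau$ over both disks. Then
$$X_+=V_+\cup(D_1\times F)\cup(D_2\times F),$$
where the last piece is glued by $\iota$, is a closed symplectic
manifold. We define $X_-$ similarly.

The homotopy determines a lift
$\hat\iota:N\times\tilde F\to A\times\tilde F$ which commutes with
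the action of $\pi_1(F)$. Attach $D_1\times\tilde F$ and, using
$\hat\iota$, also $D_2\times\tilde F$ to the preimage of $V_+$ in
$A\times\tilde F$. The result is a connected regular covering
$\hat X_+\to X_+$ with deck group $\pi_1(F)$. In particular
$\pi_1(X_+)$ surjects onto $\pi_1(F)$, and the same holds for $X_-$.

\begin{lemma}\label{ruled}
Each of $X_\pm$ is an $S^2$-bundle over a surface of the same genus
as $F$. The fiber class contains an embedded symplectic sphere, and
has intersection number $1$ with the surfaces $\{z\}\times F$ in both
caps.
\end{lemma}

We assume this for now and return to it at the end of the section.

Choose a tame almost-complex structure on $X_+$ which is a product on
$D_1\times F$ and $D_2\times F$. By (C) we have a fibration by
holomorphic spheres. As in section $3$, the spheres are holomorphic
graphs over both disks, and we define $\pi:X_+\to F$ by intersecting
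them with $\{0\}\times F\subset D_1\times F$.

This surface is a section of a sphere bundle, so its inclusion is an
isomorphism on fundamental groups. It follows that $\hat X_+$ is the
universal cover, and that $\pi$ has an equivariant lift
$\hat X_+\to\tilde F$ which is the identity over the section. The
restrictions of this lift to the surfaces $\{z\}\times\tilde F$ form
a family in $\G$ over each disk. Using (A) to choose the paths, we
apply Lemma \ref{flat} over both disks, in coordinates for which the
attached disks lie in $\{|z|<1\}$.

Restricting to $V_+$, we obtain a fibration $p:V_+\to F$ whose fibers
are symplectic annuli. It has an equivariant lift $\hat p$ such that
\begin{equation}\label{ends}
\hat p=\hat q\ \mbox{ near }\ \p_+A\times\tilde F,\qquad
\hat p\circ\hat\iota=\hat q\ \mbox{ near }\ c\times\tilde F,
\end{equation}
where $\hat q$ is the projection to $\tilde F$.

It remains to trivialize $p$. Let $\theta:A\times F\to\R/\Z$ be an
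angular coordinate on $A$. The homotopy gives a real function
$\delta$ on $N\times F$ with $\theta\circ\iota=\theta+\delta$. For
$y\in F$, consider the diffeomorphisms $e:A_+\to p^{-1}(y)$ with
$e(z)=(z,y)$ near $\p_+A$ and $e(z)=\iota(z,y)$ near $c$. They exist,
since both prescriptions preserve the symplectic orientation. The
function $\theta\circ e-\theta$ has a real lift vanishing near
$\p_+A$, and near $c$ this lift differs from $\delta(\cdot,y)$ by an
integer. A Dehn twist of $A_+$ changes the integer by one. By (B),
the maps $e$ for which it is zero form a nonempty weakly contractible
set. We can therefore choose such maps $e_y$ smoothly in $y$. Put
$$f(z,y)=e_y(z).$$

This is a diffeomorphism $A_+\times F\to V_+$, equal to the identity
near $\p_+A\times F$ and to $\iota$ near $c\times F$. The form
$f^*\omega$ is positive on each $A_+\times\{y\}$. Take the lift of
$f$ to universal covers which is the identity near the outer
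boundary. Near the inner boundary it differs from $\tilde\iota$ by a
deck transformation in $\Z\times\pi_1(F)$. The first component
vanishes by our choice of the $e_y$. The second is trivial by
(\ref{ends}), because $p\circ f=q$.

The maps constructed on the two sides both equal $\iota$ near
$c\times F$, so they fit together to give the required
diffeomorphism. This proves Lemma \ref{cut}.

\vspace{0.1in}
{\bf Proof of Lemma \ref{ruled}}

The statement is close to M. Usher's results on symplectic sums
\cite{ush}, but we give a direct argument. No parameters are needed
here.

Cap off both boundary circles of $A$ to obtain a sphere $\hat A$, and
set $X=\hat A\times F$. The manifolds $X_\pm$ arise by cutting $X$
along $\iota(c\times F)$ and capping off. We look for a symplectic
sphere in $X$ which can be cut at the same time.

Fix a smaller annulus $N_0\subset\mathrm{int}\,N$ around $c$,
identified with $[-1,1]\times S^1$. For large $L$, extend this to an
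identification of $N$ with $[-L,L]\times S^1$, and give $N$ the
resulting complex structure. Let $J_L$ be a tame almost-complex
structure on $X$ which, on $\iota(N\times F)$, is the image of the
product structure. By (C) there is an embedded $J_L$-holomorphic
sphere $S_L$ in the class of $\hat A\times\{y\}$.

The surfaces $\iota(\{z\}\times F)$ are holomorphic and homologous to
$F$, so each meets $S_L$ once and transversally. Hence
$\iota^{-1}(S_L)$ is the graph of a holomorphic map
$u_L:[-L,L]\times S^1\to F$, and
$$\int u_L^*\sigma\le\int_{S_L}\omega=\int_{\hat A}\tau .$$
For each holomorphic $1$-form $\alpha$ on $F$, the forms
$u_L^*\alpha$ are therefore holomorphic and bounded in $L^2$,
independently of $L$. Expanding in Fourier series, we see that on
$N_0$ the constant mode is $O(L^{-1/2})$ and the sum of the other
modes is exponentially small. So $u_L^*\alpha\to0$ uniformly on
$N_0$. As $F$ has positive genus, its holomorphic $1$-forms have no
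common zero, and we conclude that $du_L\to0$ uniformly on $N_0$.

For large $L$ the set $u_L(N_0)$ thus lies in a small coordinate
disk. Using a fixed cut-off function, we can change $u_L$ in the
interior of $N_0$ to a map which is constant near $c$ and whose
derivative on $N_0$ is still small. The area form on $N_0$ does not
depend on $L$, so the new graph is symplectic. This gives an embedded
symplectic sphere $S\subset X$, homologous to $S_L$, which near
$\iota(c\times F)$ has the form $\iota(N\times\{y\})$.

Cutting $S$ and attaching horizontal disks produces embedded
symplectic spheres $S_\pm\subset X_\pm$, each with intersection
number $1$ with the surfaces $\{z\}\times F$ in both caps. Using a
horizontal push-off near the cut, we find
$$S_+\cdot S_++S_-\cdot S_-=S\cdot S=0.$$
Neither of $X_\pm$ is simply connected, so by (C) neither term is
positive. Hence both vanish, and $X_\pm$ is an $S^2$-bundle over a
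surface $B_\pm$, blown up at $k_\pm$ points.

The genus of $B_\pm$ is at least that of $F$, because $\pi_1(X_\pm)$
surjects onto $\pi_1(F)$. It is at most that of $F$, because
$\{z\}\times F$ maps to $B_\pm$ with degree one. Therefore
$\chi(X_\pm)=2\chi(F)+k_\pm$. On the other hand, cutting $X$ and
adding two caps gives
$$\chi(X_+)+\chi(X_-)=\chi(X)+2\chi(F)=4\chi(F).$$
So $k_+=k_-=0$, and the lemma is proved.

\end{document}
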